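# Finite-time blow-up from arbitrarily small stable data for the three-dimensional Muskat problem with viscosity jump

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the gravity-driven two-phase Muskat problem in $\mathbb R^3$, without boundaries or surface tension, with the denser fluid below. For any two distinct positive viscosities we construct real-analytic initial graphs that satisfy the Rayleigh–Taylor condition and whose curvature blows up in finite time. The interface remains a graph, with arbitrarily small slope and arbitrarily small critical Sobolev norm, up to the singular time. Thus the small-slope and critical Sobolev global regularity theorems known for equal viscosities fail under any viscosity jump. We also show that a stable density stratification does not imply the Rayleigh–Taylor condition.

## 1. Introduction

Two fluids with viscosities $\mu^\pm>0$ and densities $\rho^->\rho^+$ occupy the regions $\{\pm(x_3-f(t,x))>0\}$, $x\in\mathbb R^2$. They obey Darcy's law
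$$\mu^\pm\mathbf u^\pm=-\nabla P^\pm-\rho^\pm e_3,\qquad \operatorname{div}\mathbf u^\pm=0 .$$
On the interface, $P^+=P^-$ and $\partial_tf=\mathbf u^\pm\cdot(-\nabla f,1)$. At infinity, $\mathbf u^\pm$ and $P^\pm+\rho^\pm x_3$ vanish. We rescale time so that $\rho^--\rho^+=\mu^-+\mu^+$. The problem becomes an equation $\partial_tf=F(f)$ whose only parameter is
$$a=\frac{\mu^--\mu^+}{\mu^-+\mu^+}\in(-1,1).$$
It is parabolic under the Rayleigh–Taylor condition
$$R(f):=1+aF(f)>0. \tag{RT}$$
The norms of $\dot W^{1,\infty}$, $\dot H^2$ and $\dot B^2_{2,q}$ are scale invariant.

### Previous results

- **Equal viscosities.** Here (RT) holds for every graph. Solutions are globally regular if the slope is less than $5^{-1/2}$ (Cameron [5]). Global well-posedness also holds for Lipschitz data that are small in $\dot H^2$ (Gancedo–Lazar [10], Alazard–Q.-H. Nguyen [2]).
- **One phase** ($a=1$). Again (RT) is automatic [14], and periodic Lipschitz data give global solutions (Dong–Gancedo–H. Q. Nguyen [8]).
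- **Viscosity jump.** Assuming (RT), the problem is locally well posed in $H^s$, $s>2$ (H. Q. Nguyen–Pausader [14], B.-V. Matioc–Prokert [12]), and in two dimensions in $B^{1+1/p}_{p,1}$ [18]. Global well-posedness is known for data of medium size in the Wiener norm (Gancedo–García-Juárez–Patel–Strain [9]) and for data small in $\dot B^1_{\infty,1}$ (H. Q. Nguyen [13]). Whether $\rho^->\rho^+$ implies (RT) is stated as an open question in [12].
- **Singularities.** Siegel–Caflisch–Howison [16] construct singular solutions from unstable data. For equal viscosities in two dimensions, some large stable graphs overturn [7], and some lose $C^4$ regularity after overturning [6]. Zlatoš [17] obtains singularities from small data on a half-plane with an impermeable bottom.

To my knowledge, no singularity arising from stable data of small slope was known in the whole space.

### New results

Write $H^\infty=\bigcap_kH^k(\mathbb R^2)$. A *smooth solution* is one that is $C^1$ in time with values in $H^\infty$.

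**Theorem 1.** *Let $0<|a|<1$, $0<\alpha<1$, $1<q\le2$ and $\varepsilon>0$. There are $T_*\in(0,\infty)$ and a smooth solution $f$ on $[0,T_*)$ with the following properties.*

1. *$f(0)$ is real analytic and $\inf R(f(0))>0$.*
2. *$f$ is bounded in $C^{1,\alpha}$ and extends continuously to $[0,T_*]$ with values in $W^{1,\infty}\cap B^2_{2,q}$. Moreover,*
$$\sup_{0\le t\le T_*}\big(\|f(t)\|_{W^{1,\infty}}+\|f(t)\|_{B^2_{2,q}}\big)<\varepsilon .$$
3. *For some $\eta>0$ and $x_*\in\mathbb R^2$,*
$$f(T_*)-\eta|x-x_*|^{1+\alpha}e^{-|x-x_*|^2}\in H^\infty .$$
*In particular $\|\nabla^2f(t)\|_\infty\to\infty$ as $t\uparrow T_*$.*
4. *$\min R(f(t))<0$ for $t$ close to $T_*$.*
5. *Every smooth solution with datum $f(0)$ agrees with $f$ on their common interval of existence. Hence there is no smooth solution on $[0,T_*]$ with this datum.*

**Theorem 2.** *For $0<|a|<1$ and $1<q\le 2$ there are $f\in C_c^\infty(\mathbb R^2)$, arbitrarily small in $W^{1,\infty}\cap B^2_{2,q}$, with $\min R(f)<0$.*

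Theorem 2 answers the question in [12] negatively. Since $B^2_{2,2}=H^2$, Theorem 1 shows that the global regularity results of [2, 5, 10] do not extend to any viscosity jump. The endpoint $B^2_{2,1}$ embeds in $\dot B^1_{\infty,1}$, so the summability index $1$ in the small-data theory of [13] is sharp for global regularity.

As in [6], the singularity appears after (RT) has been lost. I do not claim blow-up while (RT) holds. The proof uses both horizontal variables, and I make no claim about the two-dimensional problem.

### Method

Our reformulation resembles that of A.-V. Matioc and B.-V. Matioc [11], introduced for the planar problem with surface tension. They move a derivative through the double layer potential, which exchanges that potential with its adjoint and changes the unknown density. Doing this with the normal derivative makes $R$ itself the density: $\partial_tf=\mathbb A(f)R$.

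In this form, a fine perturbation of the interface feels the rest of it only through $R$ and a drift vector $V$. In Section 3 we stack many small bumps at separated scales until $R\ll|V|$ at one point, and then insert a profile that drives $R$ through zero.

In Section 4 we solve backward in time from a singular profile, following the strategy of [6]. Our implementation uses complex affine changes of variables, a version of Angenent's parameter trick [3]. Section 5 proves uniqueness by logarithmic convexity, in the manner of Agmon–Nirenberg [1].

**Notation.** Put $\Lambda=|D|$ and $[f]_y(x)=f(x)-f(x-y)$. Let
$$X=B^{2+\alpha}_{2,\infty}\subset C^{1,\alpha},\qquad Y=B^{1+\alpha}_{2,\infty}\subset C^\alpha,$$
with their Littlewood–Paley norms. The space $Y$ is an algebra.

An operator has *order $m$* if it is bounded $H^{s+m}\to H^s$ for all $s\in\mathbb R$. By interpolation it acts likewise on the spaces $B^s_{2,\infty}$. We use the standard $S^m_{1,0}$ calculus, cutting off homogeneous symbols near $\xi=0$ when necessary. By Cauchy's estimates, a map that is holomorphic into $L^2$ and locally bounded in $X$ or $Y$ is holomorphic into that space.

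## 2. The equation

### 2.1. The Rayleigh–Taylor function as density

For real $f\in H^\infty$, the fixed-time problem has a unique classical solution and $F(f)\in H^\infty$ [12]. Set
$$\mathbb A(f)u(x)=\frac1{2\pi}\,\mathrm{PV}\!\int_{\mathbb R^2}\frac{y\cdot\nabla f(x)-[f]_y}{(|y|^2+[f]_y^2)^{3/2}}\,u(x-y)\,dy .$$
Principal values are taken at $0$ and at $\infty$. The adjoint $\mathbb A(f)^*$ is the double layer potential, suitably normalized.

In [12], $F(f)=\mathcal N\vartheta$, where $(1-a\mathbb A^*)\vartheta=f$ and $\mathcal N$ is the normal derivative of the double layer potential. The classical identity $\mathcal N\mathbb A^*=\mathbb A\mathcal N$ plays the role of $(\mathbb A^*\vartheta)'=-\mathbb A\vartheta'$ in [11]. Together with $\mathcal Nf=\mathbb A1$, it eliminates $\vartheta$:
$$F(f)=\mathbb A(f)\big[1+aF(f)\big]. \tag{2.1}$$

Here is a direct proof of (2.1). With $N=(-\nabla f,1)$, Darcy's law gives
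$$N\cdot\nabla P^\pm=-\mu^\pm F-\rho^\pm .$$
Hence $\Delta P$ is the measure $(\rho^--\rho^+)R\,dx$ carried by the interface. The field
$$E(z)=\frac{\rho^--\rho^+}{4\pi}\,\mathrm{PV}\!\int\frac{z-z'}{|z-z'|^3}R(x')\,dx',\qquad z'=(x',f(x')),$$
is bounded and curl free, and its divergence is this measure. It tends to $\frac12(\rho^--\rho^+)e_3$ along the positive vertical axis. Liouville's theorem gives $\nabla P=E-\frac12(\rho^++\rho^-)e_3$. The jump relations give $N\cdot(E^++E^-)=-(\rho^--\rho^+)\mathbb A(f)R$. Adding the two formulas for $N\cdot\nabla P^\pm$ proves (2.1).

### 2.2. Operators with smooth coefficients

We need a complex version of these operators. Call $(M,f)$ *admissible* if $M$ is a complex $2\times2$ matrix with $|M-I|<\varepsilon_0$ and $f:\mathbb R^2\to\mathbb C$ satisfies $\|\nabla f\|_\infty<\varepsilon_0$. Here $\varepsilon_0$ is a small absolute constant. Dot products are bilinear. Define
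$$k(y,w)=\frac{\det M}{2\pi}\frac{(y,w)}{(My\cdot My+w^2)^{3/2}},\qquad 
\mathbb T_M(f)u=\mathrm{PV}\!\int k(y,[f]_y)\,u(x-y)\,dy,$$
$$\mathbb A_M(f)=(\nabla f,-1)\cdot\mathbb T_M(f),\qquad 
\mathbb D_M(f,u)g=\mathrm{PV}\!\int \partial_wk(y,[f]_y)\,[g]_y\,u(x-y)\,dy .$$
Thus $\mathbb D_M(f,u)g$ is the derivative of $f\mapsto\mathbb T_M(f)u$ in the direction $g$. We write $\mathbb T'_M$ for the first two components of $\mathbb T_M$, and omit $M$ when $M=I$. Finally, let
$$\lambda(p,\xi)=\frac{\sqrt{(1+p\cdot p)\,\xi\cdot\xi-(p\cdot\xi)^2}}{1+p\cdot p}.$$

**Lemma 3.** *For admissible $(M,f)$ we have $\|\mathbb A_M(f)\|_{L^2\to L^2}\le\frac12$. The following hold uniformly when $\nabla f$ and $u$ range over bounded subsets of $C_b^\infty$.*

*(i) $\mathbb T_M(f)$ has order $0$ and $\mathbb D_M(f,u)$ has order $1$. Both $\mathbb A_M(f)$ and $(1-a\mathbb A_M(f))^{-1}-1$ have order $-1$.*

*(ii) $(\nabla f,-1)\cdot\mathbb D_M(f,u)+u\,\lambda(M^{-T}\nabla f(x),M^{-T}D)$ has order $0$.*

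*(iii) If, within such a bounded family, $\nabla f_n\to\nabla f$ and $u_n\to u$ locally uniformly, then the operators in (i) converge strongly on $H^\infty$.*

*Proof.* Since $k$ is odd and homogeneous of degree $-2$,
$$\mathbb T_M(f)u=\frac12\int_{S^1}\mathrm{PV}\!\int_{\mathbb R}k\Big(e,\frac{[f]_{\tau e}}\tau\Big)u(x-\tau e)\,\frac{d\tau}\tau\,de .$$
Expand $k(e,\cdot)$ in a power series. By Calderón's theorem [4], the operator on $L^2(\mathbb R)$ with kernel $(\phi(x)-\phi(x'))^n/(x-x')^{n+1}$ has norm at most $C^{n+1}\|\phi'\|_\infty^n$. Hence $\mathbb T_M(f)$ is bounded on $L^2$. The third component of $k(e,0)$ vanishes, so $\|\mathbb A_M(f)\|\le C\|\nabla f\|_\infty\le\frac12$.

For (i) and (ii), split the kernels by a radial cutoff in $y=x-x'$. All derivatives of positive order of the far kernel of $\mathbb T_M$ are $O(\langle y\rangle^{-3})$. The far kernel of $\mathbb D_M$ satisfies this bound together with all its derivatives.

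For the near parts we use a standard fact. A kernel $\kappa(x,y)$ supported in $|y|\le1$ and satisfying
$$|\partial_x^\beta\partial_y^\gamma\kappa|\le C_{\beta\gamma}|y|^{-2-m-|\gamma|}$$
has its symbol in $S^m_{1,0}$ if $m=-1$, or if $m=0$ and $\kappa$ is odd in $y$. Taylor expansion of $[f]_y$ and $u(x-y)$ gives the following.

- The kernel of $\mathbb T_M$ is an odd kernel with $m=0$ plus a kernel with $m=-1$.
- The kernel of $\mathbb A_M$ has $m=-1$, because $y\cdot\nabla f-[f]_y$ vanishes to second order.
- The kernel multiplying $[g]_y$ in $\mathbb D_M$ is $\partial_wk(y,y\cdot\nabla f(x))u(x)$, plus an odd kernel with $m=0$, plus a kernel with $m=-1$.

In the last item the leading kernel is even and homogeneous of degree $-3$, so it gives a symbol homogeneous of degree one. Its product with $(\nabla f,-1)$ is
$$-u(x)\frac{\det M}{2\pi}\big(My\cdot My+(y\cdot\nabla f(x))^2\big)^{-3/2}.$$
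The corresponding symbol is $-u\lambda(M^{-T}\nabla f,M^{-T}\xi)$. For real arguments this follows by a linear substitution in $\Lambda g=\frac1{2\pi}\mathrm{PV}\int|y|^{-3}[g]_y\,dy$, and in general by analytic continuation.

By the $L^2$ bound and Schur's test, the far parts are smoothing to all orders, apart from a multiplication by a $C_b^\infty$ function in the case of $\mathbb D_M$. The claim about the inverse follows by iterating
$$(1-a\mathbb A)^{-1}-1=a\mathbb A(1-a\mathbb A)^{-1}=a(1-a\mathbb A)^{-1}\mathbb A .$$

For (iii), the uniform bounds and interpolation reduce the claim for $\mathbb T,\mathbb A,\mathbb D$ to $L^2$ convergence on $C_c^\infty$. There the images converge pointwise and are dominated by $C\langle x\rangle^{-2}$. The resolvent identity handles the inverses. ∎

For admissible $(M,f)$ with $f\in H^\infty$, we have
$$\mathbb T_M(f)1=\int_0^1\mathbb D_M(\tau f,1)f\,d\tau\in H^\infty. \tag{2.2}$$
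In agreement with (2.1), define
$$F_M=(1-a\mathbb A_M)^{-1}\mathbb A_M1,\qquad R_M=1+aF_M,\qquad V_M=\mathbb T'_MR_M .$$
The maps $F_M$ and $V_M$ take values in $H^\infty$. They are bounded on bounded admissible sets and holomorphic along complex lines, hence smooth. Differentiating $F_M=\mathbb A_MR_M$ gives
$$DF_M(f)g=(1-a\mathbb A_M)^{-1}\big(V_M\cdot\nabla g+(\nabla f,-1)\cdot\mathbb D_M(f,R_M)g\big). \tag{2.3}$$
By Lemma 3, uniformly on bounded sets,
$$DF_M(f)=V_M\cdot\nabla-R_M\,\lambda(M^{-T}\nabla f,M^{-T}D)+\text{order }0. \tag{2.4}$$
Set
$$\dot R_M(f)=a\,DF_M(f)[F_M(f)],\qquad Q_M=\dot R_M-V_M\cdot\nabla R_M .$$
Along a smooth solution, $Q=\partial_tR-V\cdot\nabla R$.

For real $M$ and $b$, and $\pi f(x)=f(Mx+b)$, a change of variables gives
$$F_M(\pi f)=\pi F(f),\qquad V_M(\pi f)=M^{-1}\pi V(f),\qquad Q_M(\pi f)=\pi Q(f). \tag{2.5}$$
By oddness, the principal values do not change when discs are replaced by ellipses.

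### 2.3. Low regularity

**Lemma 4.** *Let $f_\circ\in H^\infty$ with $\|\nabla f_\circ\|_\infty<\varepsilon_0$. There is $r_0\in(0,\varepsilon_0)$ such that $F_M(f)\in Y$ and $Q_M(f)\in L^2$ extend to bounded holomorphic functions on*
$$\{|M-I|<r_0,\ \|f-f_\circ\|_X<r_0\}.$$

*Proof.* We first show, for admissible $(M,f)$ with $f$ bounded in $X$, that
$$\|\mathbb T_M(f)w\|_{B^\alpha_{2,\infty}}\le C\|w\|_{B^\alpha_{2,\infty}},\qquad
\|\mathbb D_M(f,u)g\|_{B^\alpha_{2,\infty}}\le C\|u\|_{C^\alpha}\|g\|_Y. \tag{2.6}$$
Normalize the norms on the right to one. The far parts are bounded in $H^1$, by Schur's test and the expansion $k(y,[f]_y)=k(y,0)+O(|y|^{-3})$.

Let $I_j$ be the part of either integral cut off smoothly and radially to $|y|\sim2^{-j}$, $j\ge0$. *Freeze* its integrand by replacing
$$[f]_y,\quad [g]_y,\quad u(x-y),\quad w(x-y)$$
with
$$y\cdot\nabla f(x),\quad y\cdot\nabla g(x),\quad u(x),\quad w(x).$$
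The frozen integrand is odd in $y$. The error has $L^2_x$ norm $O(|y|^{\alpha-2})$, because
$$\|[f]_y-y\cdot\nabla f\|_\infty+\|[g]_y-y\cdot\nabla g\|_2\le C|y|^{1+\alpha},\qquad \|[u]_y\|_\infty+\|[w]_y\|_2\le C|y|^\alpha .$$
Thus $\|I_j\|_2\le C2^{-j\alpha}$.

To compute $\partial_iI_j$, use $x'=x-y$ as the integration variable, so that $u$ and $w$ are not differentiated. The frozen version of the resulting integrand is the $y_i$-derivative of the previous frozen integrand, and so has integral zero. The error now has $L^2_x$ norm $O(|y|^{\alpha-3})$, which gives $\|\nabla I_j\|_2\le C2^{j(1-\alpha)}$. Therefore $\|[I_j]_h\|_2\le C2^{-j\alpha}\min(1,2^j|h|)$. Summing over $j$ proves (2.6).

Now use (2.2), (2.6) and
$$\partial_i(\mathbb T_M(f)u)=\mathbb T_M(f)\partial_iu+\mathbb D_M(f,u)\partial_if .$$
They show that $\mathbb T_M(f)$ and $\mathbb A_M(f)$ map $\mathbb C\oplus Y$ boundedly into $Y$. The dependence on $(M,f)$ is holomorphic, as is that of $\mathbb D_M$, because the dyadic series converge uniformly in $L^2$.

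By Lemma 3, $1-a\mathbb A(f_\circ)$ is invertible on $Y$, and hence so is $1-a\mathbb A_M(f)$ nearby. Thus $F_M$ and $V_M$ are bounded and holomorphic with values in $Y$. The claim for $Q_M$ follows from (2.3) and (2.6). ∎

## 3. A small interface at which (RT) is being lost

From now on $0<|a|<1$, and $q\in(1,2]$ is fixed.

**Proposition 5.** *There are real functions $f_\circ=e^{\tau\Delta}\phi$, with $\tau>0$ and $\phi\in C_c^\infty$, that are arbitrarily small in $W^{1,\infty}\cap B^2_{2,q}$ and satisfy*
$$\min R(f_\circ)=0,\qquad Q(f_\circ)<0\ \text{ on }\{R(f_\circ)=0\}.$$

### 3.1. Inserting a profile at a small scale

Given $r\in\mathbb R$, $v\in\mathbb R^2$ and $\varphi\in H^\infty$ with $\|\nabla\varphi\|_\infty<\varepsilon_0$, define $U=U(\varphi)\in H^\infty$, $\mathcal R$ and $\mathcal V$ by
$$U=v\cdot\nabla\varphi+\mathbb A(\varphi)\mathcal R,\qquad \mathcal R=r+aU,\qquad \mathcal V=v+\mathbb T'(\varphi)\mathcal R. \tag{3.1}$$
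They depend linearly on $(r,v)$.

**Lemma 6.** *Let $f\in C_c^\infty$ be real and constant near $0$, with $\|\nabla f\|_\infty<\varepsilon_0/2$. Put $r=R(f)(0)$, $v=V(f)(0)$ and $f_\ell=f+\ell\varphi(\cdot/\ell)$. As $\ell\to0$,*
$$(R(f_\ell)-R(f))(\ell x)\to\mathcal R-r,\qquad (V(f_\ell)-V(f))(\ell x)\to\mathcal V-v,$$
$$\ell\,\big(\dot R(f_\ell)-v\cdot\nabla R(f_\ell)\big)(\ell x)\to\mathcal Q:=a\,DU(\varphi)\big[\mathbb A(\varphi)\mathcal R\big].$$
*The convergence is uniform in $x\in\mathbb R^2$, and in $\varphi$ on compact subsets of $\{\varphi\in H^\infty:\|\nabla\varphi\|_\infty<\varepsilon_0/2\}$.*

*Proof.* Let $f^\ell(x)=f(\ell x)/\ell$, $R^\ell(x)=R(f)(\ell x)$ and $U_\ell(x)=(F(f_\ell)-F(f))(\ell x)$. Subtracting the two instances of (2.1) and rescaling gives
$$\big(1-a\mathbb A(f^\ell+\varphi)\big)U_\ell=V(f)(\ell x)\cdot\nabla\varphi+(\nabla f^\ell+\nabla\varphi,-1)\cdot E_\ell,$$
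where
$$E_\ell=\int_0^1\mathbb D(f^\ell+\tau\varphi,R^\ell)\varphi\,d\tau .$$
The functions $\nabla f^\ell$, $R^\ell$ and $V(f)(\ell\,\cdot)$ are bounded in $C_b^\infty$. By Lemma 3, $U_\ell$ is bounded in $H^\infty$. This bound is also uniform over bounded families of complex $f\in H^\infty$ with slope less than $\varepsilon_0/2$.

The same three functions converge locally uniformly to $0$, $r$ and $v$. Lemma 3(iii) and (2.2) give $E_\ell\to r\mathbb T(\varphi)1$ and $U_\ell\to U$ in $H^\infty$. The argument still applies if $\varphi$ is replaced by a convergent family $\varphi_\ell\to\varphi$, so the convergence is uniform on compact sets. This proves the first limit. The second follows from
$$(V(f_\ell)-V(f))(\ell\,\cdot)=E'_\ell+a\mathbb T'(f^\ell+\varphi)U_\ell,$$
where $E_\ell'$ denotes the first two components of $E_\ell$.

Since $F(f_\ell)=F(f)+U_\ell(\cdot/\ell)$,
$$\ell\dot R(f_\ell)(\ell x)=a\ell\,\big(DF(f_\ell)[F(f)]\big)(\ell x)+a\,D_\varphi U_\ell[U_\ell](x).$$
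Apply the uniform bound above to $f+\tau F(f)$, with $\tau$ in a small complex disc. Cauchy's estimate shows that the first term is $O(\ell)$. By Cauchy's formula, the second tends to $aDU(\varphi)[U]$. Finally,
$$\ell\,v\cdot\nabla R(f_\ell)(\ell x)\to av\cdot\nabla U=aDU(\varphi)[v\cdot\nabla\varphi]$$
by translation invariance. Subtracting and using (3.1) gives the third limit. ∎

We record three consequences for real $\varphi\in C_c^\infty$. If $\inf R(f)>0$ and $\inf\mathcal R>0$, then $\inf R(f_\ell)>0$ for small $\ell$, since $U$ vanishes at infinity. Also, for small $\ell$ the inserted profile lies where $f$ is constant, so
$$\|\nabla f_\ell\|_\infty=\max(\|\nabla f\|_\infty,\|\nabla\varphi\|_\infty),\qquad \|f_\ell-f\|_\infty=O(\ell). \tag{3.2}$$
Finally,
$$\limsup_{\ell\to0}\|f_\ell\|_{B^2_{2,q}}^q\le\|f\|_{B^2_{2,q}}^q+C\|\varphi\|_{H^3}^q. \tag{3.3}$$
Indeed, $2^{2j}$ times the $L^2$ norm of the $j$-th dyadic block of $\ell\varphi(\cdot/\ell)$ is at most $C\|\varphi\|_{H^3}\min(2^j\ell,(2^j\ell)^{-1})$. This sequence has bounded $q$-th power sum and tends to zero for each fixed $j$.

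We will use the following expansions, valid in $H^\infty$ for $\psi\in C_c^\infty$ and $u\in\mathbb C+H^\infty$. They follow from holomorphy and parity in $\delta$:
$$\mathbb A(\delta\psi)u=\delta A_1(\psi)u+O(\delta^3),\qquad \mathbb T'(\delta\psi)u=-\nabla\Lambda^{-1}u+O(\delta^2). \tag{3.4}$$
Here $\nabla\Lambda^{-1}1:=0$, and
$$A_1(\psi)u=\frac1{2\pi}\,\mathrm{PV}\!\int\frac{y\cdot\nabla\psi-[\psi]_y}{|y|^3}u(x-y)\,dy
=-\nabla\psi\cdot\nabla\Lambda^{-1}u-\Lambda(\psi u)+\psi\Lambda u .$$

### 3.2. The destabilizing profile

**Lemma 7.** *There is a real $\Phi\in C_c^\infty$ such that $1+\partial_1\Phi\ge0$, with equality exactly at $0$, and*
$$\mathcal I(\Phi):=\partial_1\big(A_1(\Phi)[1+\partial_1\Phi]\big)(0)<0 .$$

*Proof.* Choose $\Phi_1$ supported in the unit disc with $\partial_1\Phi_1\ge-1$ and equality exactly at $0$. A product of two functions of one variable will do.

Choose a nonzero $\Phi_2\ge0$ with $|\partial_1\Phi_2|<1$, supported in a small disc about $(0,3)$ on which
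$$\partial_1^2|x|^{-3}=-3|x|^{-5}+15x_1^2|x|^{-7}<0 .$$
Let $\Phi_0=\Phi_1+\Phi_2$. Take $\chi_1\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and $\chi_2\in C_c^\infty((2,4))$ with $\chi_2(x_2)=1$ on $\operatorname{supp}\Phi_2$. Put
$$\Phi=\Phi_0+K\chi_1(x_1/L)\chi_2(x_2).$$
For fixed $K$ and large $L$, the condition on $1+\partial_1\Phi$ holds.

As $L\to\infty$, $\partial_1\Phi\to\partial_1\Phi_0$ in $H^\infty$, with error $O(L^{-1/2})$. Moreover $\nabla\Phi$ stays bounded in $C_b^\infty$, so $A_1(\Phi)$ is uniformly bounded on each $H^k$, by Lemma 3 and linearity. Since
$$\mathcal I(\Phi)=A_1(\partial_1\Phi)[1+\partial_1\Phi](0)+A_1(\Phi)[\partial_1^2\Phi](0),$$
we obtain
$$\lim_{L\to\infty}\mathcal I(\Phi)=\mathcal I(\Phi_0)+\frac K{2\pi}\int\frac{\partial_1^2\Phi_2}{|x|^3}\,dx
=\mathcal I(\Phi_0)+\frac K{2\pi}\int\Phi_2\,\partial_1^2|x|^{-3}\,dx .$$
The last integral is negative. Choose $K$ large, and then $L$ large. ∎

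By continuity there are an open disc $B\ni0$ and an interval $J=[1-\kappa_0,1+\kappa_0]$ such that, for all $\kappa\in J$,
$$\inf_{x\notin B}(1+\kappa\partial_1\Phi)>0,\qquad \kappa\,\partial_1\big(A_1(\Phi)[1+\kappa\partial_1\Phi]\big)<0\ \text{ on }\overline B .$$

Now suppose that $r>0$ and $av=(r/\omega)e_1$ with $\omega>0$ small. Take $\varphi=\omega\kappa\Phi$ in (3.1). By (3.4),
$$\mathcal R=r\big(1+\kappa\partial_1\Phi+O(\omega)\big),\qquad 
\mathbb A(\varphi)\mathcal R=r\omega\big(\kappa A_1(\Phi)[1+\kappa\partial_1\Phi]+O(\omega)\big).$$
Differentiating (3.1) gives
$$(1-a\mathbb A(\varphi))\,aDU(\varphi)[w]=\frac r\omega\,\partial_1w+a\big(D\mathbb A(\varphi)[w]\big)\mathcal R .$$
Consequently,
$$\mathcal Q=r^2\Big(\kappa\,\partial_1\big(A_1(\Phi)[1+\kappa\partial_1\Phi]\big)+O(\omega)\Big).$$
The errors are in $H^\infty$, uniformly in $r$ and $\kappa$. Thus there is $\omega_*>0$ such that, whenever $\omega\le\omega_*$:

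**(P)** For all $\kappa\in J$, we have $\inf_{x\notin B}\mathcal R>0$ and $\mathcal Q<0$ on $\overline B$. The minimum of $\mathcal R$ on $\overline B$ is positive for $\kappa=1-\kappa_0$ and negative for $\kappa=1+\kappa_0$.

We may take $\omega_*$ as small as we wish. It remains to reach a state with $r/|av|\le\omega_*$.

### 3.3. Proof of Proposition 5 and Theorem 2

**Step 1: a nonzero drift at a flat point.** Let $f=\delta_0\psi$, where $0\ne\psi\in C_c^\infty(\{x_1>0\})$ is real. By (2.1) and (3.4),
$$F(f)=-\delta_0\Lambda\psi+a\delta_0^2\Lambda\Gamma+O(\delta_0^3),\qquad \Gamma=\psi\Lambda\psi-\tfrac12\Lambda(\psi^2).$$
Here we used
$$A_1(\psi)[-\Lambda\psi]=|\nabla\psi|^2+\psi\Delta\psi+\Lambda(\psi\Lambda\psi)=\Lambda\Gamma .$$
Outside $\operatorname{supp}\psi$ we have $\Gamma(x)=\frac1{4\pi}\int|x-x'|^{-3}\psi(x')^2dx'$. Hence
$$\nabla\Gamma(0)=\frac3{4\pi}\int\frac{x\,\psi(x)^2}{|x|^5}\,dx\neq0 .$$
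Expanding the kernel directly gives $(\mathbb T'(f)1)(0)=\delta_0^2\nabla\Gamma(0)+O(\delta_0^4)$. By (3.4), $a(\mathbb T'(f)F)(0)=-a^2\delta_0^2\nabla\Gamma(0)+O(\delta_0^3)$. Therefore
$$V(f)(0)=(1-a^2)\,\delta_0^2\,\nabla\Gamma(0)+O(\delta_0^3).$$
Since $|a|<1$, for small $\delta_0$ we have $v\ne0$ and $\inf R(f)>0$. Let $\omega_0$ be the resulting value of $\omega:=r/|av|$.

**Step 2: decreasing $\omega$.** Now let $\psi\in C_c^\infty$ be radial and constant near $0$, with $a\Lambda\psi(0)=1$. This is possible because $a\ne0$. By symmetry,
$$-\nabla^2\Lambda^{-1}\psi(0)=\tfrac12\Lambda\psi(0)\,I .$$
Suppose that $\omega_*\le\omega\le\omega_0$, so that $r$ and $|v|$ are comparable. For $\varphi=\delta\psi$, (3.1) and (3.4) give
$$U=\delta(v\cdot\nabla\psi-r\Lambda\psi)+O(r\delta^2).$$
It follows that
$$\mathcal R(0)=r\big(1-\delta+O(\delta^2)\big),\qquad 
\mathcal V(0)=\big(1+\tfrac\delta2\big)v+O(|v|\delta^2),\qquad 
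\inf\mathcal R\ge r(1-C\delta).$$
The constants depend only on $a,\psi,\omega_*,\omega_0$.

Fix a small $\delta$ and insert $\delta\psi$ at a sufficiently small scale. By Lemma 6, the new interface has $\inf R>0$, and its ratio $r/|av|$ is at most $(1-\delta)\omega$. It is again constant near $0$, so the insertion can be repeated. After $n\le C/\delta$ insertions we reach $0<\omega\le\omega_*$.

**Step 3: the last insertion.** Rotate the coordinates so that $av$ is a positive multiple of $e_1$. Insert $\omega\kappa\Phi$ at a small scale $\ell$, the same for all $\kappa\in J$. By Lemma 6 and (P), we obtain a continuous path $f^\kappa\in C_c^\infty$ such that:

- $\inf_{\kappa\in J}\inf_{x\notin\ell B}R(f^\kappa)>0$;
- $\dot R(f^\kappa)-v\cdot\nabla R(f^\kappa)<0$ on $\ell\overline B$ for all $\kappa\in J$;
- $\min_{\ell\overline B}R(f^\kappa)$ has opposite signs at the two endpoints of $J$.

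By (3.2) and (3.3), the successive scales can be chosen so that
$$\|f^\kappa\|_{W^{1,\infty}}\le C(\delta_0+\delta+\omega_*),\qquad 
\|f^\kappa\|^q_{B^2_{2,q}}\le C(\delta_0^q+n\delta^q+\omega_*^q),$$
where $C$ depends only on $q$ and the three fixed profiles. Choose $\delta_0$ and $\omega_*$ small first, and then $\delta$. Since $q>1$, we have $n\delta^q\to0$ as $\delta\to0$, so both norms are arbitrarily small. The endpoint $\kappa=1+\kappa_0$ proves Theorem 2.

**Step 4: smoothing.** The three strict properties and the smallness persist for $e^{\tau\Delta}f^\kappa$ when $\tau$ is small. By the intermediate value theorem, some $f_\circ=e^{\tau\Delta}f^\kappa$ has $\min R(f_\circ)=0$. The zeros of $R(f_\circ)$ lie in $\ell B$ and are critical points. At these points $Q=\dot R=\dot R-v\cdot\nabla R<0$. ∎

## 4. Construction of the singular solution

Fix $f_\circ$ as in Proposition 5, with norm less than $\min(\varepsilon,\varepsilon_0)/2$. Translate it so that $R(f_\circ)(0)=0$, and put $c_0=-Q(f_\circ)(0)>0$. Let $r_0$ be given by Lemma 4.

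### 4.1. An analytic background solution

For real $\zeta=(M-I,b)\in\mathbb R^6$ put $\pi_\zeta f(x)=f(Mx+b)$. Let $\mathcal X_\rho$ consist of the real $f\in X$ for which $\zeta\mapsto\pi_\zeta f$ extends to a bounded holomorphic $X$-valued function on the ball $|\zeta|<\rho$ of $\mathbb C^6$. It is a Banach space under the supremum norm.

Holomorphic identities that hold for real $\zeta$ also hold for complex $\zeta$. In particular,
$$\partial_j\pi_\zeta f=\sum_kM_{kj}\,\partial_{b_k}\pi_\zeta f. \tag{4.1}$$

The Gaussian formula for $f_\circ$ shows that $f_\circ\in\mathcal X_{\rho_0}$ for some $\rho_0<r_0/2$. Decrease $\rho_0$ so that $\|\pi_\zeta f_\circ-f_\circ\|_X<r_0/8$ for $|\zeta|<\rho_0$. By Lemma 4, (2.5), (4.1) and Cauchy's estimate,
$$\|F(f_\circ+u)\|_{\mathcal X_{\rho'}}\le\frac C{\rho-\rho'},\qquad
\|F(f_\circ+u)-F(f_\circ+u')\|_{\mathcal X_{\rho'}}\le\frac{C\|u-u'\|_{\mathcal X_\rho}}{\rho-\rho'}$$
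whenever $\rho'<\rho\le\rho_0$ and $u,u'$ have $\mathcal X_\rho$ norm less than $r_0/8$.

These are the hypotheses of the abstract Cauchy–Kovalevskaya theorem of Nirenberg and Nishida [15]. It gives $t_0>0$ and a solution
$$\bar f\in C^1([-t_0,t_0];\mathcal X_{\rho_0/2}),\qquad \bar f(0)=f_\circ,\qquad \|\pi_\zeta\bar f(t)-f_\circ\|_X<r_0/4 .$$
By (4.1), $\bar f$ is a smooth solution, and $\pi_\zeta\bar f(t)$ is bounded in $H^\infty$ for $|\zeta|\le\rho_0/4$. From now on $\rho=\rho_0/16$.

Write $\bar R=R(\bar f)$. The zero set of $\bar R(0,\cdot)\ge0$ is compact, and $\partial_t\bar R=Q(f_\circ)<0$ on it. After decreasing $t_0$, there is therefore $c_1>0$ such that
$$\inf_x\bar R(t,x)>0\ \text{ for }-t_0\le t<0,\qquad Q(\bar f)\le-c_1\ \text{ wherever }|\bar R|\le c_1. \tag{4.2}$$
Let $\gamma$ solve $\gamma'(t)=-V(\bar f(t))(\gamma(t))$ with $\gamma(0)=0$. Then
$$\bar R(t,\gamma(t))=-c_0t+o(t). \tag{4.3}$$

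### 4.2. The backward equation

Let $\theta\in(0,1)$ be small, let $T>0$ be small depending on $\theta$, and put $T_*=(1+\theta/2)T$. In Sections 4.2 and 4.3, constants $C$ without subscripts are independent of $\theta$ and $T$.

For $0\le s\le T_*$ set
$$h(s,x)=\bar f\big(T-s,\,x+\gamma(T-s)\big),\qquad (p,r,v)(s)=\big(\nabla h,R(h),V(h)\big)(s,0).$$
We seek a solution of the form
$$f\big(T-s,\,x+\gamma(T-s)\big)=h(s,x)+g(s,x),\qquad g(0)=\eta g_0, \tag{4.4}$$
where $g_0=|x|^{1+\alpha}e^{-|x|^2}$. The equation for $g$ is
$$\partial_sg=-F(h+g)+F(h)+v\cdot\nabla g. \tag{4.5}$$

Define
$$m(s)=-r(s)+c_0\theta s,\qquad \beta(s)=\int_0^sm .$$
By (4.3), $m(s)=c_0(T-(1-\theta)s)+o(T)$ uniformly in $s$. Hence, for small $T$,
$$m(s)\ge c_0\theta T/4,\qquad c_0Ts/4\le\beta(s)\le1,\qquad |\gamma(T-s)|\le\rho. \tag{4.6}$$

For real $\zeta$ consider
$$G(s,\zeta)(x)=g\big(s,Mx+\beta(s)b\big). \tag{4.7}$$
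Define $h_\zeta(s)$ from $h$ in the same way. It extends holomorphically to $|\zeta|<2\rho$, with uniform bounds in $H^\infty$. By (2.5), equation (4.5) becomes
$$\partial_sG+m(s)\big[\lambda(p,M^{-T}D)-M^{-1}b\cdot\nabla\big]G=\mathcal B_\zeta G-N_\zeta(G), \tag{4.8}$$
where
$$\mathcal B_\zeta=-DF_M(h_\zeta)+M^{-1}v\cdot\nabla+m\,\lambda(p,M^{-T}D),$$
$$N_\zeta(G)=F_M(h_\zeta+G)-F_M(h_\zeta)-DF_M(h_\zeta)G .$$
These expressions make sense for complex $\zeta$.

**Lemma 8.** *For $|\zeta|<\rho$ and $0\le s\le T_*$,*
$$\|\mathcal B_\zeta w\|_X\le C\Big(\|w\|_X+\sum_{i,j}\|x_i\partial_jw\|_X+(\beta(s)+\theta s)\|\nabla w\|_X\Big).$$

*Proof.* By (2.4), up to an operator of order zero with uniform bounds, $-DF_M(h_\zeta)$ has symbol
$$\sigma(x,\xi)=-iV_M(h_\zeta)\cdot\xi+R_M(h_\zeta)\,\lambda(M^{-T}\nabla h_\zeta,M^{-T}\xi).$$
For $|\xi|=1$, $\sigma(0,\xi)$ is a bounded holomorphic function of $(M-I,\beta b)$ on the ball of radius $2\rho$. When $b=0$ it equals
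$$-iM^{-1}v\cdot\xi+r\lambda(p,M^{-T}\xi).$$
This holds for real $M$ by (2.5), and hence for complex $M$.

Since $r+m=c_0\theta s$, the operator $\mathcal B_\zeta$ is a sum of three terms: an operator of order zero, a Fourier multiplier bounded by $C(\beta+\theta s)|\xi|$, and the operator with symbol
$$\sigma(x,\xi)-\sigma(0,\xi)=\sum_{i,j}x_i\,e_{ij}(x,\xi)\,\xi_j,\qquad 
e_{ij}=\frac{\xi_j}{|\xi|^2}\int_0^1(\partial_{x_i}\sigma)(\tau x,\xi)\,d\tau .$$
After the low-frequency cutoff, the $e_{ij}$ are bounded in $S^0_{1,0}$. Moving $x_i$ past $e_{ij}(x,D)$ produces a commutator of order $-1$. The estimate follows. ∎

### 4.3. The fixed point

Let
$$d(s,\zeta)=\rho\Big(1-\frac s{4T}\Big)-|\zeta| .$$
Consider continuous $X$-valued functions $G$ on $\{0<s\le T_*,\ d>0\}$ that are holomorphic in $\zeta$, for which $g(s):=G(s,0)$ is real and (4.7) holds for real $\zeta$. Let $\mathcal E$ be the Banach space of those with finite norm
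$$\|G\|_{\mathcal E}=\sup\big(\|G\|_X+d^{1/2}\|\partial_\zeta G\|_X\big).$$
Analytic continuation from (4.7) gives
$$x_i\partial_jG=\sum_kM_{kj}\,\partial_{M_{ki}}G,\qquad \beta(s)\,\partial_jG=\sum_kM_{kj}\,\partial_{b_k}G. \tag{4.9}$$
Thus, for $s>0$, $G$ is locally bounded in $H^\infty$ and $g(s)$ is real analytic. Lemma 8, (4.6) and (4.9) give
$$\|\mathcal B_\zeta G(s,\zeta)\|_X\le C(1+\theta/T)\,d(s,\zeta)^{-1/2}\|G\|_{\mathcal E}. \tag{4.10}$$

The propagator $\mathcal P_\zeta(s,s')$ of the left side of (4.8) is the Fourier multiplier
$$\exp\Big(-\int_{s'}^sm(\tau)\big[\lambda(p(\tau),M^{-T}\xi)-iM^{-1}b\cdot\xi\big]d\tau\Big).$$
For $|\zeta|<2\rho$ the bracket has real part at least $|\xi|/2$, because $\varepsilon_0$ is small. So the multiplier is bounded by $e^{-c_0\theta T(s-s')|\xi|/8}$. In particular $\mathcal P_\zeta$ has norm at most one on $X$. Integrating this bound on each dyadic block gives
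$$\Big\|\int_0^s\mathcal P_\zeta(s,s')w(s')\,ds'\Big\|_X\le C_{\theta,T}\sup_{s'\le s}\|w(s')\|_Y. \tag{4.11}$$
By Cauchy's estimate, (4.11) also holds for $\partial_\zeta\mathcal P_\zeta$ when $|\zeta|<\rho$.

Define, with integrals taken in $L^2$,
$$\Psi G(s,\zeta)=\eta\,\mathcal P_\zeta(s,0)\big[g_0(M\,\cdot)\big]+\int_0^s\mathcal P_\zeta(s,s')\big[\mathcal B_\zeta G-N_\zeta(G)\big](s',\zeta)\,ds' .$$
This map preserves (4.7). Indeed, let $\pi_{s,\zeta}$ denote the substitution in (4.7). For real $\zeta$ we have $\pi_{s,\zeta}\mathcal P_0(s,s')=\mathcal P_\zeta(s,s')\pi_{s',\zeta}$, and the source terms transform correctly by (2.5). We estimate the three terms of $\Psi G$.

*The datum.* The function
$$g_0(Mx)=(Mx\cdot Mx)^{(1+\alpha)/2}e^{-Mx\cdot Mx}$$
is holomorphic in $M$. Its derivatives of order $k$ are $O(|x|^{1+\alpha-k})$ near $0$ and decay like a Gaussian at infinity. Splitting at $|x|=2|y|$ gives $\|[\nabla^2(g_0(M\,\cdot))]_y\|_2\le C|y|^\alpha$. So $g_0(M\,\cdot)$ is bounded in $X$ for $|\zeta|<2\rho$, and the first term has $\mathcal E$ norm at most $C_1\eta$.

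*The linear term.* By (4.10), and Cauchy's estimate on a ball of radius $d(s',\zeta)/2$, the integrand and its $\zeta$-derivative are bounded in $X$ by $C(1+\theta/T)\|G\|_{\mathcal E}$ times $d(s',\zeta)^{-1/2}$ and $d(s',\zeta)^{-3/2}$, respectively. Since $d(s',\zeta)=d(s,\zeta)+\rho(s-s')/(4T)$,
$$\int_0^sd(s',\zeta)^{-1/2}ds'\le CT,\qquad \int_0^sd(s',\zeta)^{-3/2}ds'\le CT\,d(s,\zeta)^{-1/2}.$$
Thus the linear term has norm at most $C(T+\theta)\|G\|_{\mathcal E}$. Fix $\theta$, and then $T$, so that $C(T+\theta)\le\frac14$.

*The nonlinear term.* By Lemma 4, $N_\zeta(w)$ is bounded and holomorphic into $Y$ on $\{|\zeta|<2\rho,\ \|w\|_X<r_0/2\}$. It vanishes to second order at $w=0$. Let $G,G'$ have $\mathcal E$ norm at most $2C_1\eta$, and put $n=N_\zeta(G)-N_\zeta(G')$. For small $\eta$, the chain rule and Cauchy's estimates give
$$\|n\|_Y+d^{1/2}\|\partial_\zeta n\|_Y\le C\eta\|G-G'\|_{\mathcal E}.$$
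Now use (4.11) and $d(s',\zeta)\ge d(s,\zeta)$. The nonlinear term has Lipschitz constant at most $C_{\theta,T}\,\eta$ on this ball, and this is at most $\frac14$ for small $\eta$.

The function $\Psi G$ is continuous in $L^2$ and holomorphic in $\zeta$. By (4.9) and interpolation it is continuous in $H^\infty$ for $s>0$. Hence $\Psi$ is a contraction of the closed ball of radius $2C_1\eta$ in $\mathcal E$.

At $\zeta=0$, its fixed point gives a solution $g\in C^1((0,T_*];H^\infty)$ of (4.5) with $\|g(s)\|_X\le2C_1\eta$. As $s\to0$, $g(s)\to\eta g_0$ in $L^2$, and therefore in $H^{2+\alpha'}$ for every $\alpha'<\alpha$.

### 4.4. Proof of assertions 1–4 of Theorem 1

Formula (4.4) defines a smooth solution $f$ on $[-\theta T/2,T)$, an interval of length $T_*$. The solution in Theorem 1 is its translate in time.

By Lemma 4, $\|R(f)-\bar R\|_\infty=O(\eta)$. For small $\eta$, assertions 1 and 4 follow from (4.2) and (4.3). Assertion 2 holds for small $T$ and $\eta$, since $H^{2+\alpha'}\subset W^{1,\infty}\cap B^2_{2,q}$ for $\alpha'>0$.

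The formula in assertion 3 holds with $x_*=\gamma(T)$. If $\|\nabla^2f(t_n)\|_\infty$ stayed bounded along a sequence $t_n\uparrow T$, then $f(T)$ would belong to $C^{1,1}$. This is false, so assertion 3 is proved.

For uniqueness we need one more property. For small $\eta$,
$$Q(f(t))<0\quad\text{on }\{R(f(t))=0\},\qquad -\theta T/2\le t<T. \tag{4.12}$$
To prove it, let $c_2=\min\big(c_1,\frac12|\bar R(T,\gamma(T))|\big)$. The set
$$\Sigma=\{(t,x):-\theta T/2\le t\le T,\ |\bar R(t,x)|\le c_2\}$$
is compact and does not contain $(T,\gamma(T))$. For small $\eta$ it contains all zeros of $R(f)$.

By Lemma 4, the function $W=Q_M(h_\zeta+G)-Q_M(h_\zeta)$ is holomorphic and $O(\eta)$ in $L^2$ for $|\zeta|<\rho/2$. By (2.5) it satisfies (4.9). Hence, at $\zeta=0$, applying up to two of the vector fields $x_i\partial_j$ and $\beta(s)\partial_j$ to $W$ gives functions that are $O(\eta)$ in $L^2$.

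These fields span the spatial directions away from $(s,x)=(0,0)$. The local Sobolev embedding $H^2\subset L^\infty$ therefore gives $Q(f)-Q(\bar f)=O(\eta)$ uniformly on $\Sigma\cap\{t<T\}$. Now (4.12) follows from (4.2).

## 5. Uniqueness after the loss of (RT)

The next lemma and (4.12) show that a smooth solution with the same datum cannot separate from $f$ before the singular time. This proves assertion 5 and completes the proof of Theorem 1.

**Lemma 9.** *Let $f,\tilde f$ be smooth solutions on $[t_1,t_2]$ with $f(t_1)=\tilde f(t_1)$ and $\|\nabla f(t_1)\|_\infty<\varepsilon_0$. Suppose that $Q(f(t_1))<0$ on $\{R(f(t_1))=0\}$. Then $f=\tilde f$ for $t$ close to $t_1$.*

*Proof.* Put $w=\tilde f-f$ and $f_\tau=f+\tau w$. For $t$ near $t_1$ define
$$\hat V=\int_0^1V(f_\tau)\,d\tau,\qquad \sigma(t,x,\xi)=\int_0^1R(f_\tau)\,\lambda(\nabla f_\tau,\xi)\,d\tau .$$
Let $\mathsf S$ be the symmetric part of $\sigma(t,x,D)$, and let $\mathsf J=\hat V\cdot\nabla+\frac12\operatorname{div}\hat V$, which is skew-symmetric. By (2.4),
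$$\partial_tw=\mathsf Jw-\mathsf Sw+\mathsf Kw,$$
where $\mathsf K$ is uniformly bounded on real $L^2$.

The operator $\dot{\mathsf S}=\partial_t\mathsf S+[\mathsf S,\mathsf J]$ has principal symbol
$$\dot\sigma=\partial_t\sigma-\hat V\cdot\nabla_x\sigma+\nabla_\xi\sigma\cdot\nabla_x(\hat V\cdot\xi).$$
At $t=t_1$ we have $w=\partial_tw=0$, so $\sigma=R\lambda$ and $\dot\sigma=Q\lambda+O(|R||\xi|)$. Since $R\to1$ at infinity, the hypothesis gives $C_0,c>0$ such that
$$C_0\,\sigma^2/|\xi|-\dot\sigma\ge c|\xi| .$$
With a smaller $c$, this remains true for $t$ near $t_1$. Let $\mathsf B$ be the $L^2$-bounded operator with symbol $\sigma/\langle\xi\rangle$. Gårding's inequality yields
$$\langle\dot{\mathsf S}u,u\rangle\le C_0\langle\mathsf B\mathsf Su,u\rangle+C\|u\|_2^2. \tag{5.1}$$

Suppose that $w(t_4)\ne0$ at such a time $t_4$, and let $t_3<t_4$ be the last zero of $w$ before $t_4$. On $(t_3,t_4]$ set $u=w/\|w\|_2$ and $n=\langle\mathsf Su,u\rangle$. Direct differentiation gives
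$$\frac d{dt}\log\|w\|_2=-n+\langle\mathsf Ku,u\rangle,$$
$$n'=\langle\dot{\mathsf S}u,u\rangle-2\|(\mathsf S-n)u\|_2^2+2\langle(\mathsf S-n)u,\mathsf Ku\rangle .$$
Write $\mathsf Su=(\mathsf S-n)u+nu$ in (5.1) and apply Young's inequality. This gives $n'\le C(1+|n|)$, and hence $(\operatorname{arsinh}n)'\le C$.

Integrating backward from $t_4$ shows that $n$ is bounded below on $(t_3,t_4]$. So $\frac d{dt}\log\|w\|_2$ is bounded above, and $\|w(t_4)\|_2\le C\|w(t)\|_2$ on that interval. Letting $t\downarrow t_3$ gives $w(t_4)=0$, a contradiction. ∎
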